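\documentclass[10pt]{amsart}
\usepackage{amssymb}
\theoremstyle{definition}
\newtheorem{pr}{Problem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem*{notn*}{Notation}
\newcommand{\N}{\mathbb{N}}
\newcommand{\e}{\varepsilon}
\newcommand{\B}{\mathcal{B}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\supp}{\operatorname{supp}}

\begin{document}

\title[Spreading models and coarse embeddings of $\ell_2$]{Banach spaces with an $\ell_2$ spreading model that do not coarsely contain $\ell_2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Baudier, Lancien, and Schlumprecht \cite{BLS} proved that $\ell_2$ does not coarsely embed into Tsirelson's original space. Their obstruction disappears as soon as a space has an unconditional spreading model other than $c_0$. We show that such a space may still fail to contain $\ell_2$ coarsely. For each $1\le p<\infty$ we give a reflexive example with an unconditional basis that generates $\ell_p$ isometrically as a spreading model. In a second example, every normalized weakly null sequence has a subsequence satisfying a lower $\ell_1$ estimate up to a prescribed, arbitrarily slowly growing, factor.
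\end{abstract}

\maketitle

\section{Introduction}
This paper concerns the amount of asymptotic structure that a Banach space needs in order to contain a coarse copy of Hilbert space. Building on work of Odell and Schlumprecht \cite{OS1} and Nowak \cite{N}, Ostrovskii \cite{O} showed that $\ell_2$ coarsely embeds into every infinite dimensional space with an unconditional basis and finite cotype. The first infinite dimensional space without a coarse copy of $\ell_2$ was found in \cite{BLS}, and the result was extended in \cite{BLMS1}.

\begin{thm}[\cite{BLS}, \cite{BLMS1}]
The Hamming graphs do not equi-coarsely embed into Tsirelson's original space $T^*$, nor into any reflexive Asymptotic $c_0$ space. Hence neither does $\ell_2$.
\end{thm}

There are also quasi-reflexive examples \cite{BLMS1}. All the examples known to us rest on the same obstruction, the absence of the Hamming graphs. On the other hand, these graphs equi-coarsely embed into every space with an unconditional spreading model not equivalent to the basis of $c_0$ (see \cite{BLS} and the discussion in \cite{BLMS2}). This leaves the following question.

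\begin{pr}[cf.\ \cite{BLS}]\label{problem}
Suppose that a normalized weakly null sequence in $X$ generates a spreading model that is not equivalent to the unit vector basis of $c_0$. Does $\ell_2$ coarsely embed into $X$?
\end{pr}

The answer is negative, even if the spreading model is $\ell_2$ itself.

\begin{thm}\label{main1}
For every $1\le p<\infty$ there is a reflexive Banach space $Y_p$ with a $1$-unconditional basis that generates the unit vector basis of $\ell_p$ isometrically as a spreading model, and such that $\ell_2$ does not coarsely embed into $Y_p$.
\end{thm}

The space $Y_1$ contains all the Hamming graphs isometrically. So these graphs do not decide the coarse embeddability of $\ell_2$, and a different obstruction is needed. The answer remains negative if the hypothesis is imposed on all weakly null sequences, with a rate of growth arbitrarily close to that of $\ell_1$.

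\begin{thm}\label{main2}
Let $\varphi:\N\to[1,\infty)$ be non-decreasing and unbounded. There is a reflexive Banach space $X_\varphi$ with a $1$-unconditional basis and the following properties.
\begin{itemize}
\item[(i)] Every normalized weakly null sequence in $X_\varphi$ has a subsequence $(x_i)_i$ such that, for all finite non-empty $A\subset\N$ and all scalars $(\lambda_i)_{i\in A}$,
\[
\Big\|\sum_{i\in A}\lambda_ix_i\Big\|\ge\frac{c}{\varphi(|A|)}\sum_{i\in A}|\lambda_i|,
\]
where $c>0$ is an absolute constant.
\item[(ii)] The space $\ell_2$ does not coarsely embed into $X_\varphi$.
\end{itemize}
\end{thm}

In both theorems the unit ball of $\ell_2$ also fails to embed uniformly.

Our argument bears some resemblance to the method of Argyros, Georgiou, and Motakis \cite{AGM}. They view norming functionals as measures on a well-founded tree and show that, after a small amount of mass is discarded, a sequence of such measures lives on incomparable sets. This allows a norm to be large on sequences and small on suitable trees. Here measures on trees appear in the domain of a nonlinear map. We test the map on square roots of probability measures on trees, each carried by $K$ antichains. Moving or discarding a small amount of mass changes the image only a little, yet it can clear the image from any prescribed Schreier set beyond a fixed initial interval. The two spaces are built so that nothing else can contribute much to the norm.

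Several ingredients are borrowed. The use of iterated limits to obtain concentration goes back to Kalton and Randrianarivony \cite{KR} and to \cite{BLS}. Lemma \ref{windows} is a variant of the tree decompositions of Argyros, Kanellopoulos, and Tyros \cite{AKT}. The space $Y_p$ is a diagonal space in the manner of \cite{DFJP}, and $X_\varphi$ uses saturation under constraints \cite{OS2} with increasing weights \cite{AM}.

Finally, we point out what is not settled here. By Ostrovskii's theorem our spaces cannot have finite cotype. We do not decide whether $\ell_2$ coarsely embeds into every infinite dimensional space of finite cotype, or into every infinite dimensional superreflexive space. Nor do we know whether $\varphi$ can be bounded in Theorem \ref{main2}.

\begin{notn*}
All spaces are real and all intervals are intervals of $\N$. For $E,F\subset\N$ we write $E<F$ if every element of $E$ is smaller than every element of $F$. The restriction of a sequence $y$ to $E$ is denoted by $Ey$. A finite set $F$ is a Schreier set if it is empty or $|F|\le\min F$. We write $[\N]^k$ for the set of $k$-element subsets of $\N$. Other terminology is as in \cite{LT}.
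\end{notn*}

\section{Coarse embeddings and spreading models}

For a map $f$ between metric spaces let
\begin{align*}
\omega_f(t)&=\sup\{d(f(x),f(x')):d(x,x')\le t\},\\
\rho_f(t)&=\inf\{d(f(x),f(x')):d(x,x')\ge t\}.
\end{align*}
The map is a coarse embedding if $\omega_f$ is finite and $\rho_f(t)\to\infty$ as $t\to\infty$. It is a uniform embedding if $\omega_f(t)\to0$ as $t\to0$ and $\rho_f(t)>0$ for all $t>0$. The $k$-th Hamming graph is $[\N]^k$, where the distance of two increasing $k$-tuples is the number of places at which they differ. A sequence $(x_i)_i$ generates $(v_i)_i$ as a spreading model if, for all $k$ and all scalars, $\|\sum_{i\le k}\lambda_ix_{n_i}\|$ tends to $\|\sum_{i\le k}\lambda_iv_i\|$ as $n_1\to\infty$, where $n_1<\dots<n_k$.

\begin{dfn}
A Banach space $X$ \emph{collapses the Hilbert ball} if there is a constant $C$ such that, for every bounded map $f:B_{\ell_2}\to X$ and every $0<\delta<1$,
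\[
\inf\big\{\|f(x)-f(x')\|:x,x'\text{ orthonormal}\big\}\le C\omega_f(\delta).
\]
\end{dfn}

\begin{lem}\label{consequences}
If $X$ collapses the Hilbert ball, then $\ell_2$ does not coarsely embed into $X$ and $B_{\ell_2}$ does not uniformly embed into $X$. If in addition $X$ has an unconditional basis, then it is reflexive.
\end{lem}
\begin{proof}
Let $g:\ell_2\to X$ have finite $\omega_g$ and let $r>1$. Taking $f(x)=g(rx)$ and $\delta=1/r$ gives $\rho_g(\sqrt2\,r)\le C\omega_g(1)$. So $g$ is not a coarse embedding. A uniformly continuous $f:B_{\ell_2}\to X$ is bounded, and letting $\delta\to0$ gives $\rho_f(\sqrt2)=0$.

The ball of $\ell_2$ embeds uniformly into $\ell_1$ by the Mazur map, and into $c_0$ by Aharoni's theorem \cite{A}. Thus $X$ contains neither space, and the last assertion follows from James' theorem \cite[Theorem 1.c.12]{LT}.
\end{proof}

We denote the norm of $T^*$ by $\|\cdot\|_*$ and its basis by $(t_m)_m$. This basis is normalized and $1$-unconditional, and $T^*$ is reflexive \cite{T}. In particular the basis is boundedly complete and $\|t_1+\dots+t_m\|_*\to\infty$. We shall use two more known facts, the duals of results in \cite{CO} and \cite{CJT} (see also \cite{CS}). There is a constant $C_0\ge1$ such that:
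\begin{itemize}
\item[(T1)] if $v_1,\dots,v_k\in T^*$ have disjoint supports contained in $[k,\infty)$, then $\|\sum_iv_i\|_*\le C_0\max_i\|v_i\|_*$;
\item[(T2)] $C_0^{-1}\|\sum_m\lambda_mt_m\|_*\le\|\sum_m\lambda_mt_{m+1}\|_*\le C_0\|\sum_m\lambda_mt_m\|_*$ for all scalars.
\end{itemize}

Both of our examples have the following form.

\begin{dfn}
A space $X$ with a normalized $1$-unconditional basis $(e_j)_j$ is \emph{layered} if there are seminorms $S,b_1,b_2,\dots$ on $X$, monotone in the moduli of the coordinates, with the following properties.
\begin{itemize}
\item[(L1)] For every $y\in X$ the vector $b(y)=\sum_mb_m(y)t_m$ is in $T^*$, and $\|y\|=\max\{S(y),\|b(y)\|_*\}$.
\item[(L2)] For every $\eta>0$ there is an $N$ such that no $y\in B_X$ satisfies $S(J_iy)>\eta$ for $N$ intervals $J_1<\dots<J_N$.
\end{itemize}
\end{dfn}

Since $|b(y)-b(y')|\le b(y-y')$ coordinatewise, we have
\begin{equation}\label{lip}
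\|Eb(y)\|_*\le\|Eb(y')\|_*+\|y-y'\|\qquad\text{for all }E\subset\N.
\end{equation}

\section{Spaces with an $\ell_p$ spreading model and no coarse copy of $\ell_2$}

\subsection{Measures on Trees}
We begin with the result on which both theorems depend. It contains all the nonlinear analysis of the paper.

\begin{prop}\label{key}
There is an absolute constant $C\ge1$ for which the following holds. Let $X$ be layered, $f:B_{\ell_2}\to X$ be bounded, $0<\delta<1$, $\e>0$, and $\omega=\omega_f(\delta)$. Let $K\ge2\delta^{-2}$ be an integer and let $M:\N\to\N$ satisfy $M(n)\ge n$ for all $n$.

Then there are integers $a\ge K$ and $\tau$, orthonormal vectors $x^1,x^2$, a partition of $(\tau,\infty)$ into intervals $B_1<\dots<B_K$, and a partition $\J$ of $(\tau,\infty)$ into finite intervals, such that
\[
\big\|[1,\tau]\big(f(x^1)-f(x^2)\big)\big\|\le\e
\]
and each $z\in\{f(x^1),f(x^2)\}$ has the following properties, where $M=M(a)$.
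\begin{itemize}
\item[(i)] $\|(a,\infty)b(z)\|_*\le C(\omega+\e)$.
\item[(ii)] If $G$ is the union of at most $\delta^2K$ of the $B_j$, there is a $z'\in X$ with $\|z-z'\|\le\omega$ and $S(Gz')\le2\e/a$.
\item[(iii)] Given at most $M$ Schreier sets $F_i\subset(\tau,\infty)$, there are $H\subset(\tau,\infty)$ and $z'\in X$ with $\|z-z'\|\le\omega$ and $S(Hz')\le\e/M$, such that each $F_i\setminus H$ lies in the union of two consecutive $B_j$.
\item[(iv)] Given at most $M$ members $J_i$ of $\J$, there is a $z'\in X$ with $\|z-z'\|\le\omega$ such that $S(J_iz')\le\e/M$ and $\|J_ib(z')\|_*\le\e/M$ for all $i$.
\item[(v)] If $0\le v\le b(z)$, then $\|(\tau,\infty)v\|_*\le C\|Jv\|_*+\e/M$ for some $J\in\J$.
\end{itemize}
\end{prop}

We first need a stabilization lemma. A \emph{front} is a family $\B$ of finite subsets of $\N$ such that every infinite subset of $\N$ has exactly one initial segment in $\B$. The initial segments of the members of $\B$ form a well-founded tree.

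Fix a free ultrafilter $\mathcal U$ on $\N$. An \emph{observable} on $\B$ is a map $h$ that assigns to each $s\in\B$ a real function $h(s)$ on the set of finite non-empty intervals, with all values bounded by a single constant. By well-founded recursion we extend $h$ to the proper initial segments $u$ of the members of $\B$, setting
\[
h(u)=\lim_{n\to\mathcal U}h(u\cup\{n\})\quad\text{pointwise.}
\]
We call $h$ \emph{tight} if every $\sigma$ in the pointwise closure of $h(\B)$ satisfies
\[
\lim_{n\to\infty}\ \sup_{J\subset(n,\infty)}|\sigma(J)|=0.
\]
There are two basic examples. An observable is tight if its values have the form $J\mapsto\|Jv\|_*$ with $v$ in a bounded subset of $T^*$, because the basis of $T^*$ is boundedly complete. By (L2), it is also tight if its values have the form $J\mapsto S(Jy)$ with $y$ in a bounded subset of a layered space.

\begin{lem}\label{windows}
Let finitely many observables be given, possibly on different fronts, and let $\e>0$ and $n\in\N$. There are integers $n\le n_0<q_1<n_1<q_2<\cdots$, with $n_k\ge q_k^4$ for $k\ge1$, such that the following hold for each given observable $h$ and each member $s$ of its front contained in $\{q_k:k\in\N\}$. We set $n_{-1}=1$.
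\begin{itemize}
\item[(a)] If $k\ge0$ and $J\subset[1,n_k]$, then $|h(s)(J)-h(s\cap[1,n_k])(J)|\le\e/n_k$.
\item[(b)] If $h$ is tight, $q_k\notin s$, and $J\subset(n_{k-1},n_k]$, then $|h(s)(J)|\le2^{-k}\e/n_{k-2}$.
\end{itemize}
\end{lem}
\begin{proof}
At step $k\ge1$ we choose $n_{k-1}$ and then $q_k$. Only finitely many $u\subset\{q_1,\dots,q_{k-1}\}$ need to be considered. Take $n_{k-1}$ so large that it meets the growth conditions and
\[
|h(u)(J)|\le2^{-k-1}\e/n_{k-2}
\]
for all tight $h$, all such $u$ in the domain of $h$, and all $J\subset(n_{k-1},\infty)$. Then take $q_k>n_{k-1}$ such that
\[
|h(u\cup\{q_k\})(J)-h(u)(J)|\le2^{-k-1}\e/n_{k-1}
\]
for all $h$, all such $u$ that are proper initial segments of members of the front of $h$, and all $J\subset[1,n_{k-1}]$.

Adding the second inequality over the elements of $s$ that exceed $n_k$ gives (a), with the better bound $2^{-k-1}\e/n_k$. If $q_k\notin s$, then $s\cap[1,n_k]\subset\{q_1,\dots,q_{k-1}\}$, and the first inequality gives (b).
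\end{proof}

\begin{proof}[Proof of Proposition \ref{key}]
\emph{Step 1: the measures.} We turn each infinite $P\subset\N$ into a tree. Its first $K$ elements are the roots and form the generation $G_1(P)$. Once $G_d(P)$ is defined, each $q\in G_d(P)$, taken in increasing order, receives the next $q^2$ unused elements of $P$ as its children. These form $G_{d+1}(P)$. Put $c_d(P)=\min G_d(P)$ and $c_0(P)=1$.

Give each root mass $1/K$ and divide the mass of every node equally among its children. Denote the mass of $q$ by $\mu_P(q)$. Every generation has total mass one. For a non-empty $R\subset\N$ with $|R|\le K$ define
\[
x(R,P)=\sum_{r\in R}\ \sum_{q\in G_r(P)}\Big(\frac{\mu_P(q)}K\Big)^{1/2}e_q\in B_{\ell_2},\qquad z(R,P)=f(x(R,P)).
\]
Note that $\|x(R,P)\|^2=|R|/K$.

The sets $G_1(P)\cup\dots\cup G_d(P)$ form a front $\B_d$. A bounded function of $P$ that depends only on the first $d$ generations is a function on $\B_d$. We denote its iterated limit along $\mathcal U$ by $\lim_P$. This limit does not change if $d$ is increased. If finitely many such functions have limits greater than $\eta$, then some $P$ makes all of them greater than $\eta$.

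\emph{Step 2: the choice of the generations.} Define
\begin{align*}
\beta(R)(J)&=\lim_P\|Jb(z(R,P))\|_*,\\
\gamma(R)([d,e])&=\lim_PS\big([c_{d-1}(P),c_{e+1}(P))\,z(R,P)\big).
\end{align*}
These are observables on each of the fronts $[\N]^i$, $1\le i\le K$. We have $\beta(R)(J)=\|Jv\|_*$, where $v\in T^*$ is the coordinatewise limit of $b(z(R,P))$. Hence $\beta$ is tight.

The observable $\gamma$ is tight as well. Otherwise there is an $\eta>0$ such that, for every $N$, some $\gamma(R)$ exceeds $\eta$ on $N$ intervals $[d_i,e_i]$ with $d_{i+1}\ge e_i+2$. For a suitable $P$, the vector $z(R,P)$ then has $S$-value greater than $\eta$ on $N$ successive intervals. Since $f$ is bounded, this contradicts (L2) for large $N$.

Apply Lemma \ref{windows} to these observables, with $\e$ and $n=K$, and call the resulting integers $a_0<r_0<a_1<r_1<\cdots$. Put
\[
a=a_0,\qquad R=\{r_1,\dots,r_K\},\qquad V_j=(a_j,a_{j+1}]\quad(1\le j\le K).
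\]
Thus $r_j\in V_j$, and $r_0$ is not used. For every non-empty $R'\subset R$, part (b) of the lemma and the subadditivity of $\beta(R')$ give
\begin{align}
\gamma(R')(V_j)&\le2^{-j}\e/a&&\text{if }r_j\notin R',\label{gamma}\\
\beta(R')(J)&\le\e&&\text{if }J\subset(a,\infty)\text{ meets no }V_j\text{ with }r_j\in R'.\label{beta}
\end{align}

\emph{Step 3: the choice of the nodes.} Let $M=M(a)$, $\e'=\e/((K+1)M)$, and $D=a_{K+1}+1$. For each non-empty $R'\subset R$, writing $z=z(R',P)$, consider the observables
\[
J\mapsto\|Jb(z)\|_*,\qquad J\mapsto S(Jz),\qquad J\mapsto e^*_{\min J}(z)
\]
on $\B_{r_K}$. The first two are tight. Consider also the observable on $\B_D$ that sends $[d,e]$ to $S([c_{d-1}(P),c_{e+1}(P))z)$ if $e<D$, and to $0$ otherwise.

Apply Lemma \ref{windows} to all of these, with $\e'$ and an $n\ge\max\{D,2K,2M\delta^{-2}\}$. We obtain $n_0<q_1<n_1<\cdots$. Let $Q=\{q_k:k\in\N\}$, and for $q=q_k$ put $J_q=(n_{k-1},n_k]$.

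Turn $Q$ into a tree as in Step 1, but with $2K$ roots and with $2q^2$ children for each node $q$. Let $Q_d$ be its $d$-th generation and put
\[
Z_d=\bigcup_{q\in Q_d}J_q,\qquad Z_\infty=\bigcup_{d>r_K}Z_d.
\]
The intervals $Z_1<Z_2<\cdots$ partition $(n_0,\infty)$. We have $|Q_1|=2K\le n_0$ and $|Q_{d+1}|\le2(\max Q_d)^3\le\max Z_d$. So $|Q_d|\le\min Z_d$ for every $d$. Since also $r_K\le n_0$, two applications of (T1) show that every $v\in T^*$ satisfies
\begin{equation}\label{twice}
\|(n_0,\infty)v\|_*\le C_0^2\max\big\{\|J_qv\|_*:q\in Q_1\cup\dots\cup Q_{r_K}\big\}+\|Z_\infty v\|_*.
\end{equation}

A \emph{selection} is a subtree $P$ of $Q$ with $K$ roots in which each node $q$ has exactly $q^2$ children. Its tree structure is the one given to $P$ in Step 1, and $G_d(P)=P\cap Q_d$. Let $P$ be a selection, let $R'\subset R$ be non-empty, and let $W\subset Q$ be disjoint from the first $r_K$ generations of $P$. Summing the estimates in Lemma \ref{windows}(b), we get
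\begin{equation}\label{empty}
S\big(Hz(R',P)\big)\le\e'\quad\text{and}\quad\big\|Hb(z(R',P))\big\|_*\le\e',\quad\text{where }H=\bigcup_{q\in W}J_q.
\end{equation}
In particular this holds for $H=Z_\infty$.

Now put $\tau=\max Z_{a_1}$ and $\J=\{J_q:q\in Q,\ q>\tau\}$. Let $B_j=\bigcup_{d\in V_j}Z_d$ for $j<K$ and $B_K=\bigcup_{d>a_K}Z_d$. Choose selections $P^1,P^2$ that agree in the first $a_1$ generations and are disjoint in all later ones, and set $x^i=x(R,P^i)$. These are unit vectors, and their supports are disjoint because $r_1>a_1$. By Lemma \ref{windows}(a), each of the first $\tau$ coordinates of $f(x^1)-f(x^2)$ has modulus at most $2\e'/\tau$. Therefore $\|[1,\tau](f(x^1)-f(x^2))\|\le\e$.

\emph{Step 4: moving a small amount of mass.} Fix $P\in\{P^1,P^2\}$. Let $P'$ be a selection such that every element of $P\setminus P'$ belongs to, or descends from a member of, a set $W_0\subset P$. The masses $\mu_P$ and $\mu_{P'}$ agree on $P\cap P'$. In each generation, $P\setminus P'$ and $P'\setminus P$ therefore have the same mass, and it is at most $\mu_P(W_0)$. Hence
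\begin{equation}\label{move}
\|x(R,P)-x(R,P')\|^2\le2\mu_P(W_0).
\end{equation}

Call $W\subset Q$ \emph{light} if, for some $d\ge1$, we have $W\subset\bigcup_{e\ge d+2}Q_e$ and $|W|\le\max Z_d$. The parent of each element of such a set is at least $\min Q_{d+1}$, which exceeds $\max Z_d$. Thus
\[
\mu_P(W\cap P)\le\frac{\max Z_d}{(\min Q_{d+1})^2}\le\frac1{q_1}.
\]

We claim that if $W$ is the union of at most $M$ light sets, then there is a selection $P'$ with
\begin{equation}\label{avoid}
P'\cap W=\emptyset\quad\text{and}\quad\|x(R,P)-x(R,P')\|\le\delta.
\end{equation}
Indeed, $W$ misses $Q_1\cup Q_2$. For $e\ge3$ and $q\in Q_{e-1}$ we have $|W\cap Q_e|\le M\max Z_{e-2}\le q^2$. So every node $q$ has at least $q^2$ children outside $W$. Build $P'$ from the roots of $P$, one generation at a time. For each node $q$ already chosen, keep all its children in $P\setminus W$, and complete them to $q^2$ children outside $W$. Then \eqref{move} applies with $W_0=W\cap P$, and $2\mu_P(W_0)\le2M/q_1\le\delta^2$.

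\emph{Step 5: verification of} (i)--(v). Let $z=z(R,P)$.

(i) Partition $(a,n_0]$ into intervals $I_1<\dots<I_K$ with $V_j\subset I_j$. Let $R'=R\setminus\{r_j\}$. Then $\|x(R,P)-x(R',P)\|=K^{-1/2}\le\delta$. By \eqref{beta} and Lemma \ref{windows}(a) with $k=0$, we have $\|I_jb(z(R',P))\|_*\le2\e$. Now \eqref{lip} gives $\|I_jb(z)\|_*\le\omega+2\e$. Since $a\ge K$, (T1) yields
\[
\|(a,n_0]b(z)\|_*\le C_0(\omega+2\e).
\]
Next let $q\in Q$. If $q\notin P$, put $P'=P$. Otherwise form $P'$ by exchanging $q$ for a sibling or root outside $P$, with any choice of descendants. By \eqref{move}, $\|x(R,P)-x(R,P')\|^2\le2/K\le\delta^2$. So \eqref{empty} and \eqref{lip} give $\|J_qb(z)\|_*\le\omega+\e'$. By \eqref{twice} and \eqref{empty},
\[
\|(n_0,\infty)b(z)\|_*\le C_0^2(\omega+\e')+\e'.
\]

(ii) Let $G=\bigcup_{j\in I}B_j$ with $|I|\le\delta^2K$. Put $R'=R\setminus\{r_j:j\in I\}$ and $z'=z(R',P)$. Then $\|x(R,P)-x(R',P)\|\le\delta$, so $\|z-z'\|\le\omega$. For $j\in I$, the set $\bigcup_{d\in V_j}Z_d$ is contained in $[c_{a_j}(P),c_{a_{j+1}+1}(P))$. By Lemma \ref{windows}(a) with $k=0$, the restriction of $z'$ to it has $S$-value at most $\gamma(R')(V_j)+\e'$. The rest of $G$ lies in $Z_\infty$. Hence \eqref{gamma} and \eqref{empty} give
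\[
S(Gz')\le\e/a+(K+1)\e'\le2\e/a.
\]

(iii) We may ignore the empty $F_i$. If $\min F_i\in Z_d$, let $W_i$ consist of those $q\in\bigcup_{e\ge d+2}Q_e$ for which $J_q$ meets $F_i$. This set is light, because $|W_i|\le|F_i|\le\min F_i\le\max Z_d$. Let $W=\bigcup_iW_i$ and $H=\bigcup_{q\in W}J_q$. Then $F_i\setminus H\subset Z_d\cup Z_{d+1}$, which lies in two consecutive $B_j$. Take $P'$ as in \eqref{avoid}, put $z'=z(R,P')$, and apply \eqref{empty}.

(iv) If $J_q\in\J$, then $q\in Q_e$ for some $e>a_1\ge2$, so $\{q\}$ is light. Again apply \eqref{avoid} and \eqref{empty}.

(v) Apply \eqref{twice} to $(\tau,\infty)v$, and note that $\|Z_\infty v\|_*\le\|Z_\infty b(z)\|_*\le\e'$.
\end{proof}

\subsection{Definition of the space $Y_p$}
Fix $1\le p<\infty$. Choose positive integers $(N_m)_m$ with $N_m\ge mN_{m-1}$ for $m\ge2$ and $\sum_mN_m^{-1/p}\le1$.

\begin{dfn}
For $y\in c_{00}(\N)$ let
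\begin{align*}
S(y)&=\sup\big\{\|Fy\|_p:F\text{ is a Schreier set}\big\},\\
b_m(y)&=\frac1{N_m}\sup\Big\{\sum_{i=1}^{N_m}\|F_iy\|_p:F_1<\dots<F_{N_m}\text{ are Schreier sets}\Big\},
\end{align*}
where some of the $F_i$ may be empty. The space $Y_p$ is the completion of $c_{00}(\N)$ under the norm $\|y\|=\max\{S(y),\|\sum_mb_m(y)t_m\|_*\}$.
\end{dfn}

\begin{prop}\label{Ylayered}
The space $Y_p$ is layered, and $\|y\|=\|y\|_p$ whenever $y$ is supported on a Schreier set.
\end{prop}
\begin{proof}
H\"older's inequality gives $b_m(y)\le N_m^{-1/p}\|y\|_p$. Thus $S(y)\le\|y\|\le\|y\|_p$, which proves the second assertion. The defining formulas extend to $Y_p$ by continuity, so (L1) holds. If $S(Jy)>\eta$ for $N_m$ successive intervals $J$, then $b_j(y)\ge\eta$ for all $j\le m$. Hence $\|y\|\ge\eta\|t_1+\dots+t_m\|_*$, and (L2) follows.
\end{proof}

\begin{prop}\label{Ycollapse}
The space $Y_p$ collapses the Hilbert ball.
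\end{prop}
\begin{proof}
Let $f$, $\delta$, and $\e$ be given, and put $M(n)=1+\sum_{m\le n}N_m$. Choose an integer $k\ge2\delta^{-2}$ and a multiple $K$ of $k$ with $K\ge2M(k)\delta^{-2}$. Apply Proposition \ref{key}. Let $z\in\{f(x^1),f(x^2)\}$ and $y=(\tau,\infty)z$. It is enough to bound $\|y\|$ by an absolute multiple of $\omega+\e$.

Consider the seminorm $L(w)=\max\{S(w),\|[1,a]b(w)\|_*\}$. By item (i),
\[
\|y\|\le L(y)+C(\omega+\e).
\]
Since $b_m\le S$, we have $L(w)\le\min\{\|w\|,aS(w)\}$. Consequently,
\begin{equation}\label{small}
L(Gy)\le\omega+2\e
\end{equation}
whenever $G$ is a set as in item (ii), or is the set $H$ of item (iii).

Choose Schreier subsets $F_0$ and $F_{m,1}<\dots<F_{m,N_m}$, $m\le a$, of $(\tau,\infty)$ such that
\[
S(y)\le\|F_0y\|_p+\e\quad\text{and}\quad b_m(y)\le\frac1{N_m}\sum_i\|F_{m,i}y\|_p+\frac\e a.
\]
Let $H$ be given by item (iii) for these $M(a)$ sets. Then
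\[
b_m(y)\le b_m(Hy)+u_m+\frac\e a,\quad\text{where }u_m=\frac1{N_m}\sum_i\|(F_{m,i}\setminus H)y\|_p.
\]

We first treat $m\le k$. Let $G_0$ be the union of those $B_j$ that meet $F_0\setminus H$ or some $F_{m,i}\setminus H$ with $m\le k$. There are at most $2M(k)\le\delta^2K$ of them, so \eqref{small} holds for $G_0$. Moreover,
\[
S(y)\le S(Hy)+S(G_0y)+\e\quad\text{and}\quad u_m\le b_m(G_0y)\ \text{ for }m\le k.
\]

Now let $k<m\le a$. For $1\le l\le k$, let $G_l$ be the union of those $B_j$ with $(l-1)K/k<j\le lK/k+1$. There are at most $2K/k\le\delta^2K$ of them, so \eqref{small} holds for $G_l$. Each set $F_{m,i}\setminus H$ lies in some $G_l$. Assign it to one such $l$, and let $\nu_l$ be the number of sets assigned to $l$. Dividing these into groups of at most $N_{m-1}$ sets, we obtain
\[
u_m\le\frac1{N_m}\sum_{l=1}^k(\nu_l+N_{m-1})\,b_{m-1}(G_ly)\le2\max_{1\le l\le k}b_{m-1}(G_ly),
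\]
because $\sum_l\nu_l=N_m$ and $kN_{m-1}\le N_m$. Partition $(k,a]$ into $k$ sets according to which $l$ attains this maximum. Then (T1) and (T2) give
\[
\Big\|\sum_{k<m\le a}u_mt_m\Big\|_*\le2C_0^2\max_{1\le l\le k}L(G_ly).
\]
Altogether, $L(y)\le(2+2C_0^2)(\omega+2\e)+\e$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
Combine Propositions \ref{Ylayered} and \ref{Ycollapse} with Lemma \ref{consequences}. The basis is weakly null because $Y_p$ is reflexive.
\end{proof}

\begin{rem}
The map $(n_1,\dots,n_k)\mapsto\frac12\sum_{j=1}^ke_{k(n_j+1)+j}$ embeds the $k$-th Hamming graph isometrically into $Y_1$, since the difference of two images is supported on a Schreier set.
\end{rem}

\section{A space with only large spreading models}

The hypothesis of Problem \ref{problem} involves a single sequence. In this section we arrange that every sequence satisfies it, in the strong form of Theorem \ref{main2}.

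Fix $\varphi$. Put $\theta_m=2^{-m-3}$, so that $\sum_m\theta_m=1/8$. Choose new integers $(N_m)_m$ with $N_1\ge4$, $N_{m+1}\ge N_m^2$, and $\varphi(N_m)\ge2^m$.

\begin{dfn}
Let $\|\cdot\|_{(k)}$, $k\in\N$, be norms on $c_{00}(\N)$ that satisfy
\begin{align*}
b_m(y)&=\theta_m\sup\Big\{\sum_{i=1}^d\|E_iy\|_{(\min E_i)}:d\le N_m,\ E_1<\dots<E_d\text{ finite intervals}\Big\},\\
\|y\|_{(k)}&=\max\Big\{\|y\|_\infty,\Big\|\sum_{m\ge k}b_m(y)t_m\Big\|_*\Big\}.
\end{align*}
The space $X_\varphi$ is the completion of $c_{00}(\N)$ under $\|\cdot\|=\|\cdot\|_{(1)}$.
\end{dfn}

To obtain these norms, start with $\|\cdot\|_\infty$ for every $k$ and iterate the two formulas. The iterates are $1$-unconditional and increasing. By induction they are dominated by the $\ell_1$-norm, with $b_m(y)\le\theta_m\|y\|_1$. Their limits therefore satisfy the equations, and these extend to $X_\varphi$ by continuity.

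If $N_m$ coordinates of $y$ exceed $\eta$ in modulus, then $\|y\|\ge\theta_mN_m\eta$. Since $\theta_mN_m\to\infty$, the space $X_\varphi$ is layered, with $S=\|\cdot\|_\infty$.

\begin{prop}\label{lower}
Every normalized block sequence $(x_i)_i$ in $X_\varphi$ has a subsequence that satisfies the estimate of Theorem \ref{main2}(i).
\end{prop}
\begin{proof}
For a finite non-empty set $A$, let $h$ be the least integer with $|A|\le N_h$. Then $\varphi(|A|)\ge2^{h-1}$, so $\theta_h\ge1/(16\varphi(|A|))$. Write $x=\sum_{i\in A}\lambda_ix_i$ and $\Lambda=\sum_{i\in A}|\lambda_i|$. It suffices to find a subsequence on which $\|x\|\ge\theta_h\Lambda/(5C_0)$ for all $A$ and all scalars. Put $k_1=1$ and $k_i=1+\max\supp x_{i-1}$ for $i>1$.

Suppose first that $\limsup_i\|x_i\|_{(k)}\ge1/4$ for every $k$. Passing to a subsequence and redefining the $k_i$ accordingly, we may assume that $\|x_i\|_{(k_i)}\ge1/5$ for all $i$. The intervals $[k_i,k_{i+1})$, $i\in A$, then give $b_h(x)\ge\theta_h\Lambda/5$.

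Otherwise there is a $k$ such that, after discarding finitely many terms, $\|x_i\|_{(k)}<1/4$ for all $i$. Then $\|x_i\|_\infty<1/4$ and $\|[1,k)b(x_i)\|_*\ge3/4$. For $m<k$ choose intervals that attain $b_m(x_i)$, meet $\supp x_i$, and end before $k_{i+1}$. Discard the first of them, which contributes at most $\theta_m$. The others lie in $[k_i,k_{i+1})$. Let $v^i_m$ be their contribution to $b_m(x_i)$. Then
\[
\Big\|\sum_{m<k}v^i_mt_m\Big\|_*\ge\frac34-\frac18.
\]
Passing to a subsequence, we find $v=\sum_{m<k}v_mt_m\ge0$ with $\|v\|_*\ge1/2$ and $v_m^i\ge v_m$ for all $i$ and $m<k$. Using the retained intervals of all the $x_i$, $i\in A$, at once, we see that
\begin{equation}\label{merge}
b_{m'}(x)\ge\frac{\theta_{m'}}{\theta_m}\,v_m\Lambda\qquad\text{whenever }m<k\text{ and }|A|N_m\le N_{m'}.
\end{equation}

If $\|[1,h]v\|_*\ge1/4$, then $v_m\ge2\theta_m$ for some $m\le h$. Taking $m'=h+1$ in \eqref{merge} gives $\|x\|\ge\theta_h\Lambda$. If not, then $\|(h,\infty)v\|_*\ge1/4$. Taking $m'=m+1$ for every $m>h$ and using (T2) gives $\|x\|\ge\Lambda/(8C_0)$.
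\end{proof}

\begin{prop}\label{Xcollapse}
The space $X_\varphi$ collapses the Hilbert ball.
\end{prop}
\begin{proof}
Given $f$, $\delta$, and $\e$, apply Proposition \ref{key} with any integer $K\ge2\delta^{-2}$ and with $M(n)=\sum_{m\le n}N_m$. Let $z\in\{f(x^1),f(x^2)\}$ and $y=(\tau,\infty)z$. As before, it is enough to bound $\|y\|$ by an absolute multiple of $\omega+\e$. Item (iv) gives $\|y\|_\infty\le\omega+\e$, and item (i) gives $\|(a,\infty)b(y)\|_*\le C(\omega+\e)$. It remains to estimate $\|[1,a]b(y)\|_*$.

For each $m\le a$ choose at most $N_m$ intervals $E_{m,1}<E_{m,2}<\cdots$ that meet $(\tau,\infty)$ and attain $b_m(y)$ up to $\e/a$. The first of them contributes at most $\theta_m\|y\|$.

Let $E=E_{m,i}$ with $i\ge2$, so that $\min E>\tau$. Apply item (v) to the vector $v=[\min E,\infty)b(Ey)$, and note that $\|Ey\|_\infty$ is attained on some member of $\J$. We obtain a $J=J_{m,i}\in\J$ such that the seminorm
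\[
\psi_{m,i}(w)=\max\Big\{\|(J\cap E)w\|_\infty,\ \big\|\big(J\cap[\min E,\infty)\big)b(Ew)\big\|_*\Big\}
\]
satisfies
\[
\|Ey\|_{(\min E)}\le C\psi_{m,i}(z)+\e/M.
\]
Define
\[
\psi(w)=\Big\|\sum_{m\le a}\theta_m\Big(\sum_{i\ge2}\psi_{m,i}(w)\Big)t_m\Big\|_*.
\]
Since $\psi_{m,i}(w)\le\|E_{m,i}w\|_{(\min E_{m,i})}$, this seminorm is dominated by the norm of $X_\varphi$.

There are at most $M$ intervals $J_{m,i}$. Let $z'$ be given for them by item (iv). Then $\psi_{m,i}(z')\le\e/M$ for all $m$ and $i$. Thus $\psi(z')\le\e$, and so $\psi(z)\le\omega+\e$. It follows that
\[
\|[1,a]b(y)\|_*\le\tfrac18\|y\|+C\psi(z)+2\e\le\tfrac18\|y\|+C(\omega+\e)+2\e.
\]
Adding the three estimates gives $\frac78\|y\|\le(2C+3)(\omega+\e)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
Every normalized weakly null sequence has a subsequence that is $2$-equivalent to a normalized block sequence, so (i) follows from Proposition \ref{lower}. Reflexivity and (ii) follow from Proposition \ref{Xcollapse} and Lemma \ref{consequences}.
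\end{proof}

\begin{thebibliography}{BLMS2}

\bibitem[A]{A} I. Aharoni, \emph{Every separable metric space is Lipschitz equivalent to a subset of $c_0^+$}, Israel J. Math. 19 (1974).

\bibitem[AGM]{AGM} S. A. Argyros, A. Georgiou, and P. Motakis, \emph{Non-asymptotic $\ell_1$ spaces with unique $\ell_1$ asymptotic model}, arXiv preprint (2019).

\bibitem[AKT]{AKT} S. A. Argyros, V. Kanellopoulos, and K. Tyros, \emph{Higher order spreading models}, Fund. Math. 221 (2013).

\bibitem[AM]{AM} S. A. Argyros and P. Motakis, \emph{On the complete separation of asymptotic structures in Banach spaces}, arXiv:1902.10092.

\bibitem[BLMS1]{BLMS1} F. Baudier, G. Lancien, P. Motakis, and Th. Schlumprecht, \emph{A new coarsely rigid class of Banach spaces}, arXiv:1806.00702.

\bibitem[BLMS2]{BLMS2} F. Baudier, G. Lancien, P. Motakis, and Th. Schlumprecht, \emph{The geometry of Hamming-type metrics and their embeddings into Banach spaces}, arXiv:2004.04805.

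\bibitem[BLS]{BLS} F. Baudier, G. Lancien, and Th. Schlumprecht, \emph{The coarse geometry of Tsirelson's space and applications}, J. Amer. Math. Soc. 31 (2018).

\bibitem[CJT]{CJT} P. G. Casazza, W. B. Johnson, and L. Tzafriri, \emph{On Tsirelson's space}, Israel J. Math. 47 (1984).

\bibitem[CO]{CO} P. G. Casazza and E. Odell, \emph{Tsirelson's space and minimal subspaces}, Texas Functional Analysis Seminar 1982--1983, Longhorn Notes, 1983.

\bibitem[CS]{CS} P. G. Casazza and T. J. Shura, \emph{Tsirelson's space}, Lecture Notes in Math. 1363, Springer, 1989.

\bibitem[DFJP]{DFJP} W. J. Davis, T. Figiel, W. B. Johnson, and A. Pe{\l}czy\'nski, \emph{Factoring weakly compact operators}, J. Funct. Anal. 17 (1974).

\bibitem[KR]{KR} N. J. Kalton and N. L. Randrianarivony, \emph{The coarse Lipschitz geometry of $\ell_p\oplus\ell_q$}, Math. Ann. 341 (2008).

\bibitem[LT]{LT} J. Lindenstrauss and L. Tzafriri, \emph{Classical Banach spaces I}, Springer, 1977.

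\bibitem[N]{N} P. W. Nowak, \emph{On coarse embeddability into $\ell_p$-spaces and a conjecture of Dranishnikov}, Fund. Math. 189 (2006).

\bibitem[OS1]{OS1} E. Odell and Th. Schlumprecht, \emph{The distortion problem}, Acta Math. 173 (1994).

\bibitem[OS2]{OS2} E. Odell and Th. Schlumprecht, \emph{On the richness of the set of $p$'s in Krivine's theorem}, Oper. Theory Adv. Appl. 77, Birkh\"auser, 1995.

\bibitem[O]{O} M. I. Ostrovskii, \emph{Coarse embeddability into Banach spaces}, Topology Proc. 33 (2009).

\bibitem[T]{T} B. S. Tsirelson, \emph{Not every Banach space contains an imbedding of $\ell_p$ or $c_0$}, Funct. Anal. Appl. 8 (1974).

\end{thebibliography}

\end{document}
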